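\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Al}{\mathcal{A}_{\mathrm{loc}}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\begin{center}
\large{Absolutely Continuous Spectrum and Return to Equilibrium\\ for the Heisenberg Spin Chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We give a commutator criterion for absolutely continuous spectrum of the Liouvillian of an infinite quantum spin chain in a Gibbs state, and we apply it to the spin-$\frac12$ XXZ chain. For anisotropy $|\Delta|\le 1$, which includes the Heisenberg ferromagnet and antiferromagnet, the spectrum is purely absolutely continuous apart from a simple eigenvalue at zero. This holds at every positive temperature and in every longitudinal field. Consequently, connected time correlations of local observables decay, and the chain returns to equilibrium after any local disturbance. For $|\Delta|>1$ we exclude singular continuous spectrum. The results extend to generalized Gibbs states built from finitely many local charges.
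\end{abstract}

\section{Introduction}

\subsection{Motivation}

An infinite spin chain is expected to act as a heat bath for each of its finite parts. If a thermal state is disturbed locally, the Hamiltonian evolution should carry the disturbance away and restore the state. This property is called \emph{return to equilibrium} \cite{Rob}. It holds whenever the generator of the dynamics in the thermal representation, the \emph{Liouvillian}, has absolutely continuous spectrum on the orthogonal complement of the equilibrium vector.

The classical results on this problem rest on a free system. They cover the XY chain, which reduces to free fermions \cite{AB,ArXY}, weak local perturbations of the free Fermi gas \cite{BM}, and small systems coupled to free fields \cite{JP,BFS}. Much less is known when the interaction is present at every site. Time averages are known to converge to equilibrium values along almost every space-time ray \cite{AD}, but this gives no information at a fixed site. Weaker forms of mixing were proved for Galilei invariant Fermi systems in \cite{NT}. For the Heisenberg chain, the Bethe ansatz gives a complete spectral analysis in the ferromagnetic ground state representation \cite{BT}. At positive temperature, even at infinite temperature, we know of no earlier proof that the connected autocorrelation of a single spin tends to zero.

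This paper addresses the following question: does the Heisenberg chain return to equilibrium under its own dynamics?

\subsection{Statement of results}

The answer is yes. We consider the Hamiltonian
\begin{equation}\label{ham}
H=\sum_{j\in\Z}\Big(\lambda\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big)+\mu\,\sigma^z_j\Big),
\qquad \lambda\ne0,
\end{equation}
with real $\lambda,\Delta,\mu$, in its Gibbs state at any inverse temperature $\beta\in[0,\infty)$. Theorem \ref{xxz} states that for $|\Delta|\le1$ the Liouvillian has purely absolutely continuous spectrum on the orthogonal complement of the equilibrium vector. Corollary \ref{return} deduces decay of correlations and return to equilibrium. For $|\Delta|>1$, Theorem \ref{xxz} excludes singular continuous spectrum, but we do not exclude further eigenvalues.

The method comes from parabolic dynamics. Building on the shearing arguments of Marcus \cite{Mar} and Forni and Ulcigrai \cite{FU}, Simonelli \cite{Sim} considers a unitary group $e^{tU}$ and an auxiliary operator $X$ such that $t^{-b}e^{-tU}[X,e^{tU}]$ converges for some $b>\frac12$. Under suitable bounds, vectors in the range of the limit have square integrable correlations, and hence absolutely continuous spectral measures. One then has to show that this range is dense. Related commutator criteria for mixing are in \cite{Tie}.

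Theorem \ref{main} is a criterion of this type for spin chains. The auxiliary operator is the boost of Tetel'man and of Sogo and Wadati \cite{Tet,SW}, and the limit is the commutator with the energy current. The Galilean boost plays a comparable role in \cite{NT}. Since the boost does not preserve a Gibbs state at finite temperature, it has to be cut off. The cutoff costs a factor $|t|^{1/2}$ and leaves exactly the exponent $\frac12$ that \cite{Sim} excludes. We therefore replace square integrability by an $L^1$ estimate on dyadic pieces of the spectral measure.

To prove density of the range, we apply Theorem \ref{main} repeatedly. This shows that a vector with singular spectral measure is fixed by the flows of all higher conserved charges. These charges are generated by the transfer matrix, which connects the lattice shift to the identity as the spectral parameter runs from $0$ to $\infty$. By analytic continuation in that parameter, the question reduces to one about vectors fixed by the shift (Proposition \ref{kernel}). The estimate that makes the continuation possible, in operator norm, is Lemma \ref{transfer}. In a classical setting, Zhang and Liu \cite{ZL} recently proved mixing of the KdV flow with white noise data. They also conclude by recovering translations from the integrable structure, by different means.

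\begin{remark}
Inner products are linear in the second variable. We absorb the inverse temperature into the interaction that defines the state, so the KMS condition is always taken at inverse temperature $1$.
\end{remark}

\section{Abstract conditions}

\subsection{Preliminary assumptions}

Let $\A_{[a,b]}$ be the algebra of the spins at the sites $a,\dots,b$. Let $\Al$ be the union of these algebras, $\A$ its norm closure, and $\tau$ the shift by one site to the right. For a self-adjoint $q\in\Al$ put
\[
\delta_q(A)=i\sum_{j\in\Z}[\tau^j(q),A],\qquad A\in\Al .
\]
We call $\delta_q$ a \emph{finite range generator}. Commutators of such maps are taken on $\Al$. We use four standard facts.

\begin{itemize}
\item[(F1)] The closure $\bar\delta_q$ generates a group $\alpha^q_t$ of automorphisms of $\A$ \cite[Theorem 6.2.4]{BR}. A product of $k$ generators from a fixed finite family, applied to $A\in\Al$, has norm at most $C_AC^kk!$, with $C$ independent of $A$. Hence $t\mapsto\alpha^q_t(A)$ is real analytic, and commuting generators generate commuting groups.

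\item[(F2)] By the Lieb--Robinson bound \cite{LR,NS} there is $v>0$, depending on $q$, such that for $A\in\Al$
\[
\alpha^q_t(A)=\sum_{m\ge0}A_m(t),\qquad A_m(t)\in\A_{[-m,m]},\qquad \|A_m(t)\|\le C_Ae^{v|t|-m}.
\]
The $A_m(t)$ are the differences of successive normalized partial traces.

\item[(F3)] For every self-adjoint $G\in\Al$, the group $\alpha^G$ has a unique KMS state $\omega$, the \emph{Gibbs state of} $G$. It is shift invariant, and $\omega(A\tau^j(B))-\omega(A)\omega(B)$ decays exponentially in $|j|$ for $A,B\in\Al$ \cite{Ar69,Ar75}. For $G=0$ it is the trace.

\item[(F4)] Let $\Hh$ and $\Omega$ be the GNS space and vector of $\omega$. We let $\A$ act on $\Hh$ and write $\M=\A''$. Then $\Omega$ is separating for $\M$. Define $L_G$ by $e^{itL_G}A\Omega=\alpha^G_t(A)\Omega$. The modular conjugation $J$ is an antiunitary involution with $J\Omega=\Omega$, $J\M J=\M'$ and
\[
e^{-L_G/2}A\Omega=JA^*\Omega\qquad(A\in\A);
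\]
see \cite[Sections 2.5 and 5.3]{BR}.
\end{itemize}

Fix $G$. If $\delta_q$ commutes with $\delta_G$, then $\alpha^q$ preserves $\omega$, by uniqueness of the KMS state. The \emph{Liouvillian} $L_q$ is then defined by $e^{itL_q}A\Omega=\alpha^q_t(A)\Omega$. Since $\Al$ is a core for $\bar\delta_q$,
\begin{equation}\label{ker}
\ker L_q=\big(\delta_q(\Al)\Omega\big)^\perp .
\end{equation}
The shift is implemented by the unitary $VA\Omega=\tau(A)\Omega$. By (F3), $V^j$ converges weakly to the projection onto $\C\Omega$. So \emph{every eigenvector of $V$ is a multiple of $\Omega$}.

Finally, fix a self-adjoint $h\in\Al$, write $h_j=\tau^j(h)$, and define the \emph{boost}
\[
\kappa(A)=i\sum_{j\in\Z}j\,[h_j,A],\qquad A\in\Al .
\]

\begin{lemma}\label{current}
If $\delta_q$ commutes with $\delta_h$, there is a self-adjoint $r\in\Al$ such that $\delta_q(h)=\tau(r)-r$. Moreover $[\kappa,\delta_q]=\delta_r$.
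\end{lemma}

\begin{proof}
The element $w=\delta_q(h)$ is self-adjoint and traceless, and $\delta_w=[\delta_q,\delta_h]=0$. Expand $w=\sum_Sw_SS$ in products $S\neq1$ of Pauli matrices, and put $c_S=\sum_jw_{\tau^j(S)}$. For each Pauli matrix $\sigma$ at a single site,
\[
0=\delta_w(\sigma)=2i\sum_{S:\ S\sigma=-\sigma S}c_S\,S\sigma .
\]
The products $S\sigma$ are linearly independent, and every $S\ne1$ anticommutes with some $\sigma$. Hence all $c_S$ vanish. So $w$ is a real linear combination of differences $\tau^j(S)-S$, and is of the form $\tau(r)-r$. Summation by parts gives
\[
[\kappa,\delta_q](A)=-i\sum_jj\,[\tau^{j+1}(r)-\tau^j(r),A]=\delta_r(A).\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
Let $q\in\Al$ be self-adjoint and put $\delta'=[\kappa,\delta_q]$. Suppose that
\begin{itemize}
\item[(i)] $\delta_q$ commutes with $\delta_G$;
\item[(ii)] $\delta_h$ commutes with $\delta_q$ and with $\delta_G$;
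\item[(iii)] $\delta'$ commutes with $\delta_q$.
\end{itemize}
Then every vector in the closure of $\delta'(\Al)\Omega$ has absolutely continuous spectral measure for $L_q$. Moreover, for $A,B\in\Al$,
\[
\langle JB\Omega,e^{itL_q}\delta'(A)\Omega\rangle=O(|t|^{-1/2})\qquad(|t|\to\infty),
\]
and the bound improves to $O(|t|^{-1})$ if $G=0$.
\end{theorem}

\begin{remark}
Formally, (iii) says that $\alpha^q_{-t}\circ[\kappa,\alpha^q_t]=t\,\delta'$. Thus $\kappa$ and $\delta'$ correspond to the auxiliary operator and to the limit of the normalized commutators in \cite[Theorem 1]{Sim}. For $q=h$, condition (iii) is the conservation of the total energy current.
\end{remark}

\begin{proof}
Write $\delta=\delta_q$, $\alpha_t=\alpha^q_t$ and $L=L_q$. By Lemma \ref{current}, $\delta'$ is a finite range generator. Fix $A,B\in\Al$. Constants may depend on $A$ and $B$, but not on $t$ or on the large integer $\ell$. Let
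\[
f_\ell(j)=\operatorname{sgn}(j)\max\big(0,\min(|j|,\,2\ell-|j|)\big),\qquad
K_\ell=\sum_jf_\ell(j)h_j,\qquad \kappa_\ell=i[K_\ell,\,\cdot\,].
\]
The function $f_\ell$ is $1$-Lipschitz, equals $j$ on $[-\ell,\ell]$, and vanishes outside $[-2\ell,2\ell]$. We take $\ell$ so large that $\kappa_\ell$ and $\kappa$ agree on $A$ and on $B$.

\medskip
\noindent I. \emph{The shear.} We claim that, in the norm of $\A$,
\begin{equation}\label{shear}
\kappa_\ell(\alpha_t(A))=\alpha_t(\kappa(A))+t\,\alpha_t(\delta'(A))+O(e^{-\ell/4})
\qquad\text{for }|t|\le\frac{\ell}{2v}.
\end{equation}
Put $\delta'_\ell=-i[\delta(K_\ell),\,\cdot\,]$. This is a bounded map of norm $O(\ell^2)$, and it equals $[\kappa_\ell,\delta]$ on $\Al$. Hence it agrees with $\delta'$ on $\A_{[-m,m]}$ for $m\le\ell-m_0$, where $m_0$ is a constant. Also
\begin{equation}\label{deriv}
\frac{d}{ds}\,\alpha_{-s}\big(\kappa_\ell(\alpha_s(A))\big)
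=\frac{d}{ds}\,i[\alpha_{-s}(K_\ell),A]
=\alpha_{-s}\big(\delta'_\ell(\alpha_s(A))\big).
\end{equation}
The norm of $\delta'$ on $\A_{[-m,m]}$ is $O(m+1)$, so $\bar\delta'$ can be applied term by term to the series in (F2). For $|s|\le\ell/(2v)$ this gives
\[
\big\|\delta'_\ell(\alpha_s(A))-\bar\delta'(\alpha_s(A))\big\|
\le C\sum_{m>\ell-m_0}(\ell^2+m)\,e^{v|s|-m}\le C\ell^2e^{-\ell/2}.
\]
By (iii) and (F1), $\bar\delta'(\alpha_s(A))=\alpha_s(\delta'(A))$. Integrating \eqref{deriv} from $0$ to $t$ and applying $\alpha_t$ proves \eqref{shear}.

\medskip
\noindent II. \emph{Integration by parts.} Consider the bounded self-adjoint operator $X=K_\ell-JK_\ell J$ on $\Hh$ and the vector $\zeta_\ell=X\Omega$. We first show that
\begin{equation}\label{zeta}
\|\zeta_\ell\|\le C\sqrt\ell .
\end{equation}
Let $W=\delta_G(K_\ell)$. It is self-adjoint, and $W\Omega=iL_GK_\ell\Omega$. By (F4), $\zeta_\ell=(1-e^{-L_G/2})K_\ell\Omega$. Since $|1-e^{-x/2}|^2\le\frac14x^2(1+e^{-x})$ for real $x$,
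\[
\|\zeta_\ell\|^2\le\tfrac14\big(\|W\Omega\|^2+\|e^{-L_G/2}W\Omega\|^2\big)=\tfrac12\|W\Omega\|^2 .
\]
By (ii) and Lemma \ref{current}, $\delta_G(h)=\tau(r)-r$ for some self-adjoint $r\in\Al$. Subtracting a constant, we may assume $\omega(r)=0$. Then
\[
W=\sum_j\big(f_\ell(j-1)-f_\ell(j)\big)\,\tau^j(r).
\]
There are $O(\ell)$ nonzero coefficients, each of modulus at most $1$. So $\|W\Omega\|^2\le C\ell$ by (F3), and \eqref{zeta} follows. If $G=0$, then $\zeta_\ell=0$.

Now let $B'=JBJ\in\M'$. For any $Y\in\A$,
\[
XY\Omega=[K_\ell,Y]\Omega+Y\zeta_\ell,\qquad
XB'\Omega=-J[K_\ell,B]\Omega+B'\zeta_\ell .
\]
We insert these in $\langle B'\Omega,XY\Omega\rangle=\langle XB'\Omega,Y\Omega\rangle$ and use that $B'$ commutes with $Y^*$. The result is
\begin{equation}\label{ibp}
\langle JB\Omega,[K_\ell,Y]\Omega\rangle
=\big\langle B'\zeta_\ell-J[K_\ell,B]\Omega,\;Y\Omega\big\rangle-\langle Y^*\Omega,\,B'^*\zeta_\ell\rangle .
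\end{equation}

Let $\nu$ be the complex spectral measure with Fourier transform
\[
\hat\nu(t)=\int e^{it\xi}\,d\nu(\xi)=\langle JB\Omega,e^{itL}\delta'(A)\Omega\rangle .
\]
Apply \eqref{shear} to $\Omega$, pair with $JB\Omega$, and use \eqref{ibp} with $Y=\alpha_t(A)$. For $|t|\le\ell/(2v)$ we obtain
\begin{align*}
t\,\hat\nu(t)={}&i\big\langle B'\zeta_\ell-J[K_\ell,B]\Omega,\;e^{itL}A\Omega\big\rangle
-i\big\langle A^*\Omega,\;e^{-itL}B'^*\zeta_\ell\big\rangle\\
&-\big\langle JB\Omega,\;e^{itL}\kappa(A)\Omega\big\rangle+O(e^{-\ell/4}).
\end{align*}
A function $\langle\phi,e^{\pm itL}\psi\rangle$ is the Fourier transform of a measure of total variation at most $\|\phi\|\|\psi\|$. Also $[K_\ell,B]$ does not depend on $\ell$. Hence there are measures $\nu_\ell$ such that
\begin{equation}\label{key}
t\,\hat\nu(t)=\hat\nu_\ell(t)+O(e^{-\ell/4})\quad\text{for }|t|\le\frac\ell{2v},
\qquad \|\nu_\ell\|\le C(1+\|\zeta_\ell\|)\le C\sqrt\ell .
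\end{equation}
Taking $\ell=\lceil2v|t|\rceil$ gives both decay estimates.

\medskip
\noindent III. \emph{Absolute continuity.} Choose a smooth $\varphi$ supported in $\{\frac12\le|t|\le2\}$ with $\sum_{k\in\Z}\varphi(2^{-k}t)=1$ for $t\neq0$. Put $\varphi_1(t)=\varphi(t)/t$ and $\ell_k=\lceil2^{k+2}v\rceil$, and fix a large $k_0$. By \eqref{key},
\[
\hat\nu(t)=\sum_{k\ge k_0}2^{-k}\varphi_1(2^{-k}t)\,\hat\nu_{\ell_k}(t)+E(t),
\]
where $E$ is bounded and decays exponentially. In particular $E\in L^2(\R)$.

The function $\varphi_1(2^{-k}t)$ is the Fourier transform of a function whose $L^1$ norm does not depend on $k$. So the $k$-th term of the sum is the Fourier transform of a function of $L^1$ norm at most $C2^{-k}\|\nu_{\ell_k}\|\le C2^{-k/2}$. These norms are summable. Therefore $\nu$, as a tempered distribution, is the sum of an $L^1$ function and an $L^2$ function. So $\nu$ is absolutely continuous.

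The vectors $JB\Omega$ with $B\in\Al$ are dense in $\Hh$. Hence the spectral projection of $L$ onto any Lebesgue null set annihilates $\delta'(A)\Omega$. This proves the theorem.
\end{proof}

\section{Applications to the XXZ chain}

Conjugation by $\sigma^z_j$ at all odd sites is an automorphism of $\A$ that takes the chain \eqref{ham} with parameters $(\lambda,\Delta,\mu)$ to the chain with parameters $(-\lambda,-\Delta,\mu)$. It carries KMS states to KMS states and preserves all the spectral properties considered here. We may therefore assume that $\Delta\ge0$.

\subsection{The transfer map}

Write $\Delta=\cos\gamma$, with $\gamma\in[0,\pi/2]$ if $\Delta\le1$, and $\gamma=i\eta$ with $\eta>0$ if $\Delta>1$. Put
\[
s(u)=\frac{\sinh\gamma u}{\sin\gamma},\qquad \chi=s'(0)>0,
\]
where $s(u)=u$ for $\gamma=0$. The function $s$ is odd and real on $\R$. It satisfies $s(i)=i$ and
\begin{equation}\label{trig}
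s(u+i)\,s(u-i)=s(u)^2+1,\qquad s(u+i)+s(u-i)=2\Delta\,s(u).
\end{equation}
Moreover $s(u\pm i)\ne0$ for $|\operatorname{Im}u|<1$.

Add an auxiliary spin, labelled $*$, and let $\sigma^\pm=\frac12(\sigma^x\pm i\sigma^y)$. The six-vertex $R$-matrix, written as a $2\times2$ matrix in the auxiliary spin, is
\[
R_{*j}(u)=\frac1{s(u+i)}
\begin{pmatrix}
s\big(u+\frac i2(1+\sigma_j^z)\big)& i\sigma_j^-\\[2pt]
i\sigma_j^+& s\big(u+\frac i2(1-\sigma_j^z)\big)
\end{pmatrix}.
\]
It is symmetric in its two spins, and $R(0)$ is the swap $P$. By \eqref{trig},
\begin{equation}\label{unit}
R(u)^{-1}=R(-u)=R(\bar u)^* ,
\end{equation}
so $R(u)$ is unitary for real $u$. It satisfies the Yang--Baxter equation \cite[Chapter 9]{Bax}
\begin{equation}\label{ybe}
R_{*1}(u-w)R_{*2}(u)R_{12}(w)=R_{12}(w)R_{*2}(u)R_{*1}(u-w).
\end{equation}
Differentiation at $0$ gives $PR_{01}'(0)=-ih$, where
\[
h=\tfrac\chi2\big(\sigma^x_0\sigma^x_1+\sigma^y_0\sigma^y_1+\Delta(\sigma^z_0\sigma^z_1-1)\big).
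\]
From now on $\kappa$ is the boost of this $h$. Let
\[
M_{[a,b]}(u)=R_{*a}(u)R_{*,a+1}(u)\cdots R_{*b}(u),\qquad \Sigma=\{u\in\C:|\operatorname{Im}u|<\tfrac12\}.
\]

\begin{lemma}\label{transfer}
For $A\in\A_{[a,b]}$, the limit
\[
\Theta_u(A)=\lim_{n\to\infty}M_{[a,b+n]}(u)^{-1}\,A\,M_{[a,b+n]}(u)
\]
exists in norm, locally uniformly on $\Sigma$. It acts trivially on the auxiliary spin, does not depend on the choice of $[a,b]$, and is a holomorphic function from $\Sigma$ to $\A$. At $u=0$, the $n$-th term of the sequence differs from the limit by $O(u^n)$, and the $k$-th Taylor coefficient of the limit lies in $\A_{[a,b+k+1]}$. Finally $\Theta_0=\tau$.
\end{lemma}

\begin{remark}
Quasilocality of charges derived from transfer matrices was studied in the Hilbert--Schmidt norm in \cite{IMP}. We need the operator norm because $\omega$ is in general not the trace. The matrix $N$ below is, up to normalization, the fused spin-$1$ Lax operator \cite{KRS}. Factors $\tanh^n$ like the one in \eqref{schwarz} are familiar from the analysis of fusion hierarchies \cite{KP}.
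\end{remark}

\begin{proof}
Every operator on the auxiliary spin and finitely many sites splits uniquely as $E+F$, where $E$ acts trivially on the auxiliary spin and $F$ has zero partial trace over it. Conjugation by $R_{*j}$, for a site $j$ outside the support, fixes $E$. We show that $F$ decays exponentially under repeated conjugations.

Put $\rho(u)=s(u)/(s(u)^2+1)$. Multiplying the $2\times2$ matrices and using \eqref{trig} and \eqref{unit}, we find, modulo terms that act trivially on the auxiliary spin,
\begin{align*}
R_{*j}^{-1}\sigma_*^\pm R_{*j}&\equiv\rho(u)\big(\sigma^\pm_*\,s(u\mp i\sigma^z_j)\pm i\Delta\,\sigma^z_*\sigma^\pm_j\big),\\
R_{*j}^{-1}\sigma_*^z R_{*j}&\equiv\rho(u)\big(\sigma^z_*\,s(u)+2i(\sigma^+_*\sigma^-_j-\sigma^-_*\sigma^+_j)\big).
\end{align*}
Suppose first that $\Delta>0$. Use the basis $\phi_1=\sigma^+_*$, $\phi_0=\sqrt{\Delta/2}\,\sigma_*^z$, $\phi_{-1}=-\sigma_*^-$, and put $d=\sqrt{2\Delta}$. Then $R_{*j}^{-1}\phi_pR_{*j}\equiv\sum_{p'}\phi_{p'}(N_j)_{p'p}$, where
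\[
N_j(u)=\rho(u)\begin{pmatrix}
s(u-i\sigma_j^z)&id\,\sigma_j^-&0\\
id\,\sigma_j^+&s(u)&id\,\sigma_j^-\\
0&id\,\sigma_j^+&s(u+i\sigma_j^z)
\end{pmatrix}.
\]
It follows that
\[
M_{[1,n]}^{-1}\,\phi_p\,M_{[1,n]}\equiv\sum_{p'}\phi_{p'}N^{(n)}_{p'p},\qquad N^{(n)}=N_n\cdots N_1 .
\]

\emph{The matrix $N_j(u)$ is unitary when $\operatorname{Im}u=-\frac12$.} Indeed, on $\C^3\otimes\C^2$ the matrix $N_j/\rho$ is the direct sum of two scalars $s(u-i)$ and two copies of
\[
\begin{pmatrix}s(u+i)&id\\ id&s(u)\end{pmatrix}.
\]
On this line $s(u+i)=\bar z$, where $z=s(u)$. So the block is $(|z|^2+d^2)^{1/2}$ times a unitary matrix. By \eqref{trig}, $s(u-i)=2\Delta z-\bar z$ and $z^2+\bar z^2=2\Delta|z|^2-1$. Therefore
\[
|s(u-i)|^2=|z|^2+2\Delta=|z|^2+d^2,\qquad
|\rho(u)|=\frac{|z|}{|\bar z|\,|s(u-i)|}=\frac1{|s(u-i)|},
\]
which proves the claim. In particular $\|N^{(n)}\|=1$ on this line.

If $\Delta=0$, take $\phi_0=\sigma^z_*$ instead. Then $N_j$ is the sum of the matrix above with $d=0$, which is diagonal and unitary on the line, and a bounded matrix with nonzero entries only in the positions $(\pm1,0)$. A product containing two factors of the second kind vanishes. So in all cases $\|N^{(n)}\|\le C(n+1)$ on the line $\operatorname{Im}u=-\frac12$.

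By \eqref{unit}, $M(u)^*=M(\bar u)^{-1}$. Since $\phi_p^*=\pm\phi_{-p}$, this gives
\[
N^{(n)}_{p'p}(\bar u)=\pm N^{(n)}_{-p',-p}(u)^* .
\]
So the entries of $N^{(n)}$ are bounded by $C(n+1)$ on both boundary lines of $\Sigma$. They are holomorphic and bounded on the closed strip. They vanish to order $n$ at $0$, because $\rho(0)=0$. The function $\tanh(\pi u/2)$ maps $\Sigma$ conformally onto the unit disc and vanishes at $0$. Dividing by its $n$-th power and applying the Phragm\'en--Lindel\"of principle, we obtain
\begin{equation}\label{schwarz}
\big\|N^{(n)}_{p'p}(u)\big\|\le C(n+1)\,\big|\tanh(\pi u/2)\big|^n,\qquad u\in\Sigma .
\end{equation}

Now split $M_{[a,b+n]}^{-1}AM_{[a,b+n]}=E_n+F_n$ as at the start of the proof, and write $F_0=\sum_p\phi_pA_p(u)$. The $A_p$ are holomorphic on $\Sigma$ with values in $\A_{[a,b]}$. Then
\[
F_n=\sum_{p,p'}\phi_{p'}\,\tau^b\big(N^{(n)}_{p'p}\big)A_p ,
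\]
and $E_{n+1}-E_n$ is the first component of $R_{*,b+n+1}^{-1}F_nR_{*,b+n+1}$. By \eqref{schwarz}, both $F_n$ and $E_{n+1}-E_n$ are $O\big((n+1)|\tanh(\pi u/2)|^n\big)$, locally uniformly on $\Sigma$. Since $E_n\in\A_{[a,b+n]}$, the statements about convergence, holomorphy and Taylor coefficients follow.

The factors $R_{*j}$ with $j<a$ commute with $A$, so the limit does not depend on $[a,b]$. At $u=0$ the successive swaps move each spin of $A$ one site to the right.
\end{proof}

\subsection{Commutators with the boost}

Define
\[
\delta_z=\delta_{\sigma^z_0},\qquad \delta_2=\delta_h,\qquad \boxed{\delta_{n+1}=[\kappa,\delta_n]}\quad(n\ge2),
\]
and let $\Theta^{(k)}:\Al\to\Al$ be the $k$-th derivative of $\Theta_u$ at $u=0$. The next lemma is the classical construction of the conserved charges from the boost \cite{Tet,SW}. We prove it in the infinite volume form that we need.

\begin{lemma}\label{charges}
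The maps $\delta_z,\delta_2,\delta_3,\dots$ are pairwise commuting finite range generators, and $[\kappa,\delta_z]=0$. For $A\in\Al$ and $k\ge0$,
\begin{equation}\label{taylor}
\Theta^{(k)}(A)-\delta_2^k(\tau(A))\in\sum_{n\ge3}\delta_n(\Al).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{ybe} at $w=0$ gives Sutherland's identity \cite{Sut}
\[
i[h_j,R_{*j}R_{*,j+1}]=R'_{*j}R_{*,j+1}-R_{*j}R'_{*,j+1}.
\]
Let $M=M_{[a,b]}$, let $f(j)=c_1j+c_0$, and let $D=i\sum_{a\le j<b}f(j)[h_j,\,\cdot\,]$. Summing Sutherland's identity over $j$ gives
\[
D(M)=c_1M'+f(a-1)\,R'_{*a}R_{*a}^{-1}M-f(b)\,MR_{*b}^{-1}R'_{*b}.
\]
Let $A\in\A_{[a+1,b-1]}$ and $\tilde A=M^{-1}AM$. Since $D$ is a derivation,
\[
D(\tilde A)-M^{-1}D(A)M=[\tilde A,M^{-1}D(M)]
=c_1\,\partial_u\tilde A-f(b)\,[\tilde A,R_{*b}^{-1}R'_{*b}].
\]
The boundary term at $a$ has dropped out because $A$ commutes with $R'_{*a}R_{*a}^{-1}$.

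Fix $A$ and $k$, and take $[a,b]$ large. By Lemma \ref{transfer}, modulo $u^{k+2}$ we have $\tilde A=\Theta_u(A)$ and $M^{-1}D(A)M=\Theta_u(D(A))$, and the Taylor coefficients of $\tilde A$ lie in $\A_{[a+1,b-1]}$. So the boundary term at $b$ vanishes to this order. On $\A_{[a+1,b-1]}$ we have $D=c_1\kappa+c_0\delta_2$. Comparing coefficients of $u^k$ gives
\begin{equation}\label{boost}
[\kappa,\Theta^{(k)}]=\Theta^{(k+1)},\qquad[\delta_2,\Theta^{(k)}]=0 .
\end{equation}

We have $\Theta^{(0)}=\tau$, and $[\kappa,\tau]=\delta_2\tau$ by the definition of $\kappa$. Hence $\Theta^{(k)}=p_k\tau$, where $p_0=1$ and $p_{k+1}=[\kappa,p_k]+p_k\delta_2$. By induction, for $k\ge1$, the map $p_k$ is $\delta_{k+1}$ plus a noncommutative polynomial in $\delta_2,\dots,\delta_k$. Its only monomial that involves $\delta_2$ alone is $\delta_2^k$, with coefficient $1$.

By \eqref{boost}, $\delta_2$ commutes with every $p_k$. By induction it commutes with every $\delta_n$. Lemma \ref{current} then shows, again by induction, that every $\delta_n$ is a finite range generator. The Jacobi identity
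\[
[\delta_{m+1},\delta_n]=[\kappa,[\delta_m,\delta_n]]-[\delta_m,\delta_{n+1}]
\]
and induction on $m$ give $[\delta_m,\delta_n]=0$ for all $m,n\ge2$. Since $\delta_z(h)=0$, the map $\delta_z$ commutes with $\kappa$ and $\delta_2$, hence with all $\delta_n$. Finally, \eqref{taylor} follows from the form of $p_k$ and from commutativity.
\end{proof}

\subsection{The spectrum of the Liouvillian}

The dynamics $\alpha_t$ of \eqref{ham} is generated by
\[
\delta_H=\frac{2\lambda}{\chi}\,\delta_2+\mu\,\delta_z .
\]
We call $\omega$ an \emph{equilibrium state} if it is the Gibbs state of some $G$ for which $\delta_G$ is a finite real linear combination of $\delta_z,\delta_2,\delta_3,\dots$. The thermal state at inverse temperature $\beta\in[0,\infty)$ is the case $\delta_G=\beta\delta_H$.

Fix an equilibrium state. By Lemma \ref{charges}, the generators $\delta_H$, $\delta_z$ and $\delta_n$ have Liouvillians, which we denote by $L$, $L_z$ and $L_n$. Their unitary groups commute with each other and with $V$. Put
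\[
\K=\bigcap_{n\ge3}\ker L_n .
\]

\begin{proposition}\label{kernel}
If $0\le\Delta\le1$, then $\K=\C\Omega$. If $\Delta=\cosh\eta>1$, then $e^{2\pi iL_2/\eta}$ is the identity on $\K$.
\end{proposition}

\begin{proof}
Let $\psi\in\K$ and $A\in\Al$. We claim that
\begin{equation}\label{cont}
\langle\psi,\Theta_u(A)\Omega\rangle=\langle\psi,e^{iuL_2}VA\Omega\rangle\qquad\text{for all }u\in\R .
\end{equation}
Both sides are real analytic in $u$, by Lemma \ref{transfer} and (F1). By \eqref{taylor} and \eqref{ker} they have the same Taylor series at $0$. This proves \eqref{cont}.

If $\Delta>1$, then $R(2\pi/\eta)=R(0)$, so $\Theta_{2\pi/\eta}=\tau$. The second assertion follows from \eqref{cont}.

Now let $0\le\Delta\le1$. As $u\to+\infty$,
\[
R_{*j}(u)\longrightarrow e^{-i\gamma/2}\exp\big(\tfrac{i\gamma}2\sigma^z_*\sigma^z_j\big).
\]
Suppose that $A\in\A_{[a,b]}$ satisfies $\delta_z(A)=0$, that is, $A$ commutes with $\sum_{j=a}^b\sigma^z_j$. Then $A$ commutes with the limit of $M_{[a,b]}(u)$. For real $u$, conjugation by $R_{*j}(u)$ with $j>b$ is an isometry that fixes $A$. Therefore
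\begin{equation}\label{infty}
\|\Theta_u(A)-A\|=\big\|M_{[a,b]}(u)^{-1}AM_{[a,b]}(u)-A\big\|\longrightarrow0\qquad(u\to+\infty).
\end{equation}
Averaging over the periodic group generated by $\delta_z$ shows that the vectors $A\Omega$ of this kind are dense in $\ker L_z$.

Let $\psi\in\K\cap\ker L_z$ and put $\psi_u=V^*e^{-iuL_2}\psi\in\ker L_z$. By \eqref{cont} and \eqref{infty}, $\psi_u\to\psi$ weakly as $u\to+\infty$. Since $\psi_{u+t}=e^{-itL_2}\psi_u$, the limit $\psi$ is fixed by $e^{-itL_2}$ for every $t$. Thus $\psi_u=V^*\psi$ for all $u$, and so $V^*\psi=\psi$. This shows that
\begin{equation}\label{neutral}
\K\cap\ker L_z=\C\Omega .
\end{equation}

It remains to remove the restriction to $\ker L_z$. Let $\mathcal G$ be the group of automorphisms generated by the flows of the $\delta_n$ with $n\ge3$. These automorphisms, the shift, and the rotations generated by $\delta_z$ extend to $\M$ through their implementing unitaries. The orthogonal projection $\Pi$ onto $\K$ is the projection onto the $\mathcal G$-invariant vectors.

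Let $A\in\Al$ be an eigenvector of $\delta_z$. By the mean ergodic theorem, $\Pi A\Omega=\lim_kB_k\Omega$, where each $B_k$ is a convex combination of elements $g(A)$ with $g\in\mathcal G$. Let $B\in\M$ be a weak cluster point of the bounded sequence $B_k$. Then $B\Omega=\Pi A\Omega$. Since $\Omega$ is separating, $B$ is $\mathcal G$-invariant. The rotations multiply $B$ by the same phases as $A$.

It follows that $BB^*$ and $B^*\tau(B)$ are invariant under $\mathcal G$ and under the rotations. By \eqref{neutral} and the separating property, they are scalars, say $c'$ and $c$. Hence
\[
c'\,\tau(B)=BB^*\tau(B)=c\,B .
\]
If $B\neq0$, then $c'>0$, so $B\Omega$ is an eigenvector of $V$. In either case $\Pi A\Omega\in\C\Omega$. The eigenvectors of $\delta_z$ span $\Al$, and therefore $\K=\C\Omega$.
\end{proof}

\begin{theorem}\label{xxz}
Let $L$ be the Liouvillian of the chain \eqref{ham} in an equilibrium state, for example in the thermal state at any $\beta\in[0,\infty)$.

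\smallskip
\noindent\textbf{a.} If $|\Delta|\le1$, then $L\Omega=0$ and $L$ has purely absolutely continuous spectrum on $\Omega^\perp$.

\smallskip
\noindent\textbf{b.} If $|\Delta|>1$, then $L$ has no singular continuous spectrum.
\end{theorem}

\begin{proof}
As explained above, we may assume that $\Delta\ge0$. We apply Theorem \ref{main} to $\delta_q=\delta_H$ and to $\delta_q=\delta_n$. By Lemma \ref{charges}, the corresponding maps $\delta'$ are $\frac{2\lambda}{\chi}\delta_3$ and $\delta_{n+1}$. In each case $\delta_q$, $\delta'$, $\delta_h$ and $\delta_G$ lie in the span of $\delta_z,\delta_2,\delta_3,\dots$. So conditions (i), (ii) and (iii) all hold.

Let $\psi$ lie in the singular subspace of $L$, which includes all eigenvectors. By Theorem \ref{main} for $\delta_H$, the vector $\psi$ is orthogonal to $\delta_3(\Al)\Omega$. Hence $\psi\in\ker L_3$ by \eqref{ker}.

Suppose that $\psi\in\ker L_n$ for some $n\ge3$. Then $\psi$ lies in the singular subspace of $L_n$. By Theorem \ref{main} for $\delta_n$, it is orthogonal to $\delta_{n+1}(\Al)\Omega$, so $\psi\in\ker L_{n+1}$. By induction, the singular subspace of $L$ is contained in $\K$.

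\smallskip
\noindent\textbf{a.} In this case $\K=\C\Omega$ by Proposition \ref{kernel}.

\smallskip
\noindent\textbf{b.} The subspace $\K$ is invariant under the commuting groups $e^{itL_2}$ and $e^{itL_z}$. The first is periodic on $\K$ by Proposition \ref{kernel}, and the second is periodic on all of $\Hh$. So $\K$ is spanned by their joint eigenvectors. These are eigenvectors of $L$, because $e^{itL}=e^{2i\lambda tL_2/\chi}\,e^{i\mu tL_z}$.
\end{proof}

\section{Applications to relaxation}

A state on $\A$ is \emph{normal} with respect to $\omega$ if it is given by a density matrix on $\Hh$. Examples are the states $A\mapsto\omega(Y^*AY)/\omega(Y^*Y)$ produced by a local operation $Y$. If $\omega$ is thermal, the thermal state of $H+W$ at the same temperature is also normal, for every self-adjoint $W\in\A$, however large \cite[Section 5.4.1]{BR}.

\begin{corollary}\label{return}
Let $|\Delta|\le1$ and let $\omega$ be an equilibrium state of the chain \eqref{ham}. For all $A,B,Y\in\A$,
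\[
\lim_{t\to\pm\infty}\omega\big(B\,\alpha_t(A)\,Y\big)=\omega(BY)\,\omega(A).
\]
For every state $\omega'$ that is normal with respect to $\omega$,
\[
\lim_{t\to\pm\infty}\omega'(\alpha_t(A))=\omega(A).
\]
\end{corollary}

\begin{proof}
By Theorem \ref{xxz} and the Riemann--Lebesgue lemma, $e^{itL}$ converges weakly to the projection onto $\C\Omega$. For $B',Y'\in\M'$ we get
\[
\langle B'\Omega,\alpha_t(A)Y'\Omega\rangle=\langle Y'^*B'\Omega,e^{itL}A\Omega\rangle\longrightarrow\omega(A)\,\langle B'\Omega,Y'\Omega\rangle .
\]
The space $\M'\Omega$ is dense in $\Hh$, and $\|\alpha_t(A)\|=\|A\|$. So $\alpha_t(A)\to\omega(A)1$ in the weak operator topology, and hence against every density matrix. Both statements follow.
\end{proof}

\begin{remark}
For $|\Delta|\le1$, the induction in the proof of Theorem \ref{xxz} shows that $\ker L_3=\K=\C\Omega$. So $\delta_3(\Al)\Omega$ is dense in $\Omega^\perp$, and the rates in Theorem \ref{main} hold for a dense set of observables. We do not obtain a rate for an arbitrary local observable. The conserved charges are no obstacle to Corollary \ref{return}, because they are infinite sums and do not define vectors in $\Hh$.
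\end{remark}

\end{document}
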